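# The Borel complexity of orbit equivalence: a sharp lower bound for all nonamenable groups, and Törnquist's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a countable nonamenable group. We show that conjugacy of arbitrary probability-preserving actions of any countable group is Borel reducible to orbit equivalence of free mixing actions of $\Gamma$. The same map is a reduction to conjugacy and to stable W\*-equivalence. In particular, these relations are Borel complete and complete analytic. For some $\Gamma$ this lower bound is the exact complexity. We also show that orbit equivalence of free ergodic actions of $\mathbb F_2\times\mathbb F_\infty$ is bireducible with the universal orbit equivalence relation of the unitary group. This proves Törnquist's conjecture on the complexity of isomorphism of II$_1$ factors.

## 1. Introduction

All actions of countable groups on probability spaces are measure preserving (pmp), and all such spaces are standard. We consider five relations between free ergodic actions of $\Gamma$:

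- *conjugacy*: there is a $\Gamma$-equivariant isomorphism;
- *orbit equivalence* (OE): the orbit relations are isomorphic;
- *stable OE*: their restrictions to some non-null sets are isomorphic;
- *W\*-equivalence*: the crossed products are isomorphic;
- *stable W\*-equivalence*: the crossed products have isomorphic nonzero corners.

The first is the finest and the last is the coarsest. All five are analytic in the Polish space of actions of $\Gamma$ on $[0,1]$.

### Previous results

Epstein [Ep] proved that every nonamenable group has continuum many orbit inequivalent free ergodic actions, building on [Hj, GP, Io2, GL]. The following improvements hold for every nonamenable $\Gamma$.

- There are uncountably many actions that are pairwise not W\*-equivalent (Ioana [Io2]), even stably (Bowen–Hoff–Ioana [BHI]).
- $E_0$ reduces to OE of free mixing actions, and this relation is not classifiable by countable structures (Epstein–Ioana–Kechris–Tsankov, see [IKT]).
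- None of the five relations is Borel on free weakly mixing actions (Gardella–Lupini [GaL], extending Epstein–Törnquist [ET]).

These proofs produce families of actions in which each OE class contains only countably many classes of parameters. They do not recover the parameter from the OE class.

Sasyk and Törnquist [ST1, ST2] showed that isomorphism of separable II$_1$ factors lies above isomorphism of countable structures and below an action of the unitary group $U(\ell^2)$. Törnquist conjectured that it is universal for actions of $U(\ell^2)$; see [TL].

### New results

Let $\mathsf C$ be simultaneous conjugacy of sequences in $\mathrm{Aut}([0,1],\mathrm{Leb})$. Conjugacy of pmp actions on $[0,1]$ of any countable group reduces to $\mathsf C$. Let $\mathsf U$ be the universal orbit equivalence relation of Borel actions of $U(\ell^2)$.

**Theorem A.** *Let $\Gamma$ be a countable nonamenable group. There is a Borel map $T\mapsto\beta_T$ from sequences in $\mathrm{Aut}([0,1],\mathrm{Leb})$ to free mixing actions of $\Gamma$ such that the following are equivalent:*

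1. *$T$ and $T'$ are simultaneously conjugate;*
2. *$\beta_T$ and $\beta_{T'}$ are conjugate;*
3. *$\beta_T$ and $\beta_{T'}$ are stably W\*-equivalent.*

**Corollary B.** *Let $\Gamma$ be nonamenable. The following hold on the free ergodic actions of $\Gamma$, and also on its free mixing actions.*

1. *$\mathsf C$ reduces to each of the five relations. In particular, so does isomorphism of ergodic transformations.*
2. *Each of the five relations is Borel complete (isomorphism of countable graphs reduces to it) and is a complete analytic set.*
3. *Conjugacy is bireducible with $\mathsf C$, so its complexity does not depend on $\Gamma$.*

Thus W\*-equivalence always lies between $\mathsf C$ and $\mathsf U$. Both bounds are attained.

**Theorem C.**

1. *There is a nonamenable group for which OE and W\*-equivalence of free mixing actions are bireducible with $\mathsf C$. So no strictly more complex relation can replace $\mathsf C$ in Theorem A.*
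2. *OE and W\*-equivalence of free ergodic actions of $\mathbb F_2\times\mathbb F_\infty$ are bireducible with $\mathsf U$. Consequently, isomorphism of separable II$_1$ factors is bireducible with $\mathsf U$.*

We do not decide whether $\mathsf U$ reduces to $\mathsf C$.

### Method

Following Ioana and Epstein, we co-induce the action of a free group on $\mathbb T^2$ along a subrelation obtained from the Gaboriau–Lyons theorem. We first randomize the subrelation to make it malnormal. We then store $T$ in a Markov field along it, a twisted version of Häggström's divide-and-colour model [Hä]. A resampling argument, in the spirit of [Po2, Io1], shows that an orbit equivalence or its inverse carries the torus labels to data that do not depend on this field. The usual separability argument is then needed only on one fixed space, where it excludes countably many values of a real parameter. The proof of Theorem C(2) is independent of Sections 3–7.

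## 2. Conventions

Null sets are ignored. Choices from countable sets are made measurably, using the Lusin–Novikov theorem. We write $L^2_0$ for the mean-zero functions in $L^2$.

**Borel families.** Each family of actions below is a fixed Borel action on a standard Borel space, with an atomless invariant probability measure that is a Borel function of the parameter. Identify the space with $[0,1]$ and apply the distribution function of the measure. This gives a Borel map into the space of actions on $([0,1],\mathrm{Leb})$.

**Labelled extensions.** Let $Y$ be a free pmp $\Gamma$-space and $L$ a standard Borel space. We view $Y\times L^\Gamma$ as the set of pairs $(y,\ell)$ with $\ell:\Gamma y\to L$, and put $\gamma(y,\ell)=(\gamma y,\ell)$. A law for $\ell$ that is measurable in $y$ and depends only on the orbit $\Gamma y$ defines a pmp extension of $Y$. Its orbits project bijectively onto orbits of $Y$, so elements of the full group of $Y$ lift to it.

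**Lemma 2.1.** *Let $\tilde D\to D$ be a factor map of pmp actions of a countable group $K$. Suppose the fibre over $d$ is, measurably in $d$, a product of probability spaces indexed by a countable set $I_d$. Suppose each $k\in K$ acts through bijections $I_d\to I_{kd}$ and isomorphisms of the corresponding factors.*

*If $\varphi\in L^2(\tilde D)$ is invariant, there are measurable equivariant assignments of finite sets $J_n(d)\subset I_d$ such that, over $d$, the function $\varphi$ depends only on the coordinates in $\bigcup_nJ_n(d)$.*

*Proof.* The $L^2$-space of the fibre is the orthogonal sum, over finite $J\subset I_d$, of the tensor products of the $L^2_0$-spaces of the factors in $J$. Let $J_n(d)$ be the union of those $J$ for which the component of $\varphi$ has norm greater than $1/n$. ∎

## 3. A malnormal free subrelation

In Sections 3–7, fix a nonamenable group $\Gamma$. Let $F$ be the free group with basis $h,g,s_0,s_1,\dots$, and put
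$$H=\langle h\rangle,\qquad \Lambda=\langle h,s_0,s_1,\dots\rangle .$$
When $F$ acts within the $\Gamma$-orbits, we call the orbits of a subgroup $L\le F$ *$L$-classes*.

**Proposition 3.1.** *There are a free mixing $\Gamma$-space $(X,\mu)$ and a free pmp action of $F$ on $X$, with $Fx\subset\Gamma x$, such that:*

*(a) $h$ is ergodic;*

*(b) if $O\ne O'$ are $F$-classes in one $\Gamma$-orbit and $\gamma\in\Gamma$, then $\gamma O\cap O'$ is finite;*

*(c) $\mu\{x:\gamma x\in Fx\}\to0$ as $\gamma\to\infty$.*

*Proof.* The Bernoulli shift $X'=[0,1]^\Gamma$ carries a free action of $\mathbb F_2$ within the $\Gamma$-orbits in which one generator is ergodic ([GL, Theorem 1 and the proof of Proposition 14]; see also [MT]). The conjugates of that generator by the powers of the other are ergodic and freely generate a free group.

Split these conjugates into two infinite families $(S_i)_{i\ge1}$ and $(S'_i)_{i\ge1}$. In the full group of $S_i'$, choose a freely acting cyclic group $K_i$ of order $m_i=16^i+1$. The free product of all the groups $\langle S_i\rangle$ and $K_i$ then acts freely on $X'$. Call the $K_i$-orbits *$i$-blocks*.

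Extend $X'$ by independent uniform labels to a Bernoulli shift $X$. Use the new labels in each $i$-block to choose a uniformly random permutation of that block, independently over all $i$ and all blocks. For each $i$ these permutations define an element $\sigma_i$ of the full group of $X$. Enumerate the basis of $F$ as $f_1=h,f_2,\dots$, and let $f_i$ act as $\sigma_iS_i$.

*Paths.* Fix an orbit of $X'$, so that only the $\sigma_i$ are random. For a nonempty reduced word $f=f_{i_n}^{\epsilon_n}\cdots f_{i_1}^{\epsilon_1}$ and a point $x$ of the orbit,
$$fx=(k_nS_{i_n})^{\epsilon_n}\cdots(k_1S_{i_1})^{\epsilon_1}x$$
with random $k_j\in K_{i_j}$. The $j$th step uses one pair $(u,\sigma_{i_j}u)$ in one $i_j$-block.

Consecutive letters with the same index have the same sign. By the normal form in a free product, the displayed word is therefore nontrivial and determines $k_1,\dots,k_n$. Also, the subword strictly between two letters $k_j^{\pm1},k_l^{\pm1}$ with $i_j=i_l$ does not lie in $K_{i_j}$, so no block is used twice.

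Hence $F$ acts freely. Moreover, for each point $y$, the event $\{fx=y\}$ is either empty or prescribes exactly one pair in each of $n$ distinct blocks. Put
$$w(f)=\prod_j(m_{i_j}-1)^{-1},\qquad w(1)=1.$$
Then $\mathbb P(fx=y)\le w(f)$, and
$$\sum_f w(f)^{1/2}\le\sum_{n\ge0}\Big(2\sum_{i\ge1}4^{-i}\Big)^n=3 .$$

(c) We have $\mu\{\gamma x\in Fx\}=\sum_f\mu\{fx=\gamma x\}$. Each term is at most $w(f)$ and tends to $0$ as $\gamma\to\infty$. Apply dominated convergence.

(b) Fix points $x,\hat x$ of the orbit and $\gamma\in\Gamma$. Let $E(f,f')$ be the event that $Fx\ne F\hat x$ and $\gamma fx=f'\hat x$. Condition on $fx$. This fixes at most one pair in each block. The equation $f'\hat x=\gamma fx$, if it is possible, now prescribes one pair for each letter of $f'$, in distinct blocks.

If a prescribed pair is one of the fixed pairs, the equation forces $Fx=F\hat x$. Otherwise each prescribed pair in an $i$-block has conditional probability at most $1/(m_i-1)$, independently of the others. Thus $\mathbb P(E(f,f'))\le w(f')$. By symmetry it is also at most $w(f)$, and hence at most $w(f)^{1/2}w(f')^{1/2}$. By Borel–Cantelli, only finitely many of these events occur. This proves (b).

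(a) Let $x'\in X'$ be the image of $x\in X$. Define $\kappa_n\in K_1$ by $h^{n+1}x=\kappa_nS_1h^nx$ for $n\in\mathbb Z$. By the description of paths, the $\kappa_n$ are independent and uniform given $x'$. On the factor $(x',\kappa)$, the transformation $h$ acts by
$$(x',\kappa)\mapsto(\kappa_0S_1x',\ \mathrm{shift}(\kappa)).$$
By Kakutani's random ergodic theorem [Ka], such a skew product is ergodic if the maps $kS_1$, $k\in K_1$, have no common nontrivial invariant set. This holds because $S_1$ is ergodic.

Given $x'$, prescribing $\kappa_{-N},\dots,\kappa_N$ imposes separate conditions on finitely many $1$-blocks. Letting $N\to\infty$, we see that the labels on distinct $1$-blocks remain independent given $(x',\kappa)$. By Lemma 2.1, it suffices to show that a finite set $J(x)\subset\Gamma x$ with $J(hx)=J(x)$ must be empty. If $\gamma x\in J(x)$ on a non-null set, Poincaré recurrence puts infinitely many distinct points $\gamma h^nx$ in $J(x)$, which is impossible. ∎

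## 4. The actions

### Normalizing the parameter

Let $Z=[0,1]\times\{0,1,2,3\}$, with normalized Lebesgue measure $\nu$. Index the given sequence as $T=(T_i)_{i\ge2}$ and put $T_1=\mathrm{id}$. Define involutions $a_i$ of $Z$, for $i\ge0$, as follows.

- $a_0$ fixes sheet $0$ and exchanges $(r,1)$ with $(r,2)$.
- For $i\ge1$, $a_i$ fixes sheet $2$ and exchanges $(r,0)$ with $(T_ir,1)$.
- On sheet $3$, each $a_i$ reflects $[0,2^{-i}]$ and fixes the rest.

Call such sequences $a=(a_i)$ *admissible*. The fixed set of $a_0$ is sheet $0$, and $a_1a_i$ acts on it as $T_i$ for $i\ge 2$. Hence two sequences $T,T'$ are simultaneously conjugate if and only if their admissible sequences are. Also,
$$\nu(\operatorname{supp}a_i)=\tfrac12+2^{-i-2}.\tag{4.1}$$

Let $\lambda\mapsto a_\lambda$ be the action of $\Lambda$ on $Z$ given by $h\mapsto\mathrm{id}$ and $s_i\mapsto a_i$. Write $|\lambda|$ for the number of letters $s_i^{\pm1}$ in the reduced word $\lambda$; letters $h^{\pm1}$ are not counted.

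### The base

Embed $F$ in $\mathrm{SL}_2(\mathbb Z)$ so that $h$ is hyperbolic. Let $V\subset\mathbb T^2$ be the conull set of points with trivial $F$-stabilizer. Let $Y_0$ be the extension of $X$ by two independent labellings:

- labels $p(u)\in V$ with $p(fu)=fp(u)$ for $f\in F$, Haar distributed and independent over the $F$-classes (this is Epstein's co-induction);
- independent uniform signs $\omega(u)\in\{\pm1\}$.

Almost surely $p$ is injective on each $\Gamma$-orbit. The signs will be needed in Section 7.

### The Markov field

Fix $\rho\in(0,1)$. Its value will be chosen in Section 6, independently of $a$.

On each orbit of $Y_0$, the edges $(u,hu)$ and $(u,s_iu)$ form a forest whose components are the $\Lambda$-classes. Declare all $h$-edges open, and each $s_i$-edge open independently with probability $\rho$. Independently for each open cluster, give one vertex a label in $Z$ of law $\nu$, and extend along open edges by
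$$z(hu)=z(u),\qquad z(s_iu)=a_iz(u).$$
The law does not depend on the starting vertices. Now forget which edges were open. Let $Y_a$ be the extension of $Y_0$ by the labels $z$, and let $\beta_T$ be the action of $\Gamma$ on $Y_a$.

Given the point of $Y_0$, the labels $z$ on distinct $\Lambda$-classes are independent, and on each class they form a tree-indexed Markov chain. Write $\operatorname{gr}(S)=(\mathrm{id},S)_*\nu$. For $\lambda\in\Lambda$, the conditional law of $(z(u),z(\lambda u))$ is
$$\rho^{|\lambda|}\operatorname{gr}(a_\lambda)+(1-\rho^{|\lambda|})\,\nu\otimes\nu.\tag{4.2}$$

Let $\nu_a$ be the law of $(z(\lambda u))_{\lambda\in\Lambda}$. It is invariant under the shift $(\lambda\cdot x)(\lambda')=x(\lambda'\lambda)$. The Koopman representation $U$ of this shift satisfies
$$\langle U_\lambda\xi,\xi\rangle\to0\quad\text{as }|\lambda|\to\infty,\qquad \xi\in L^2_0(Z^\Lambda,\nu_a).\tag{4.3}$$
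To see this, we may assume that $\xi$ depends only on a finite subtree. The path joining this subtree to its translate has at least $|\lambda|-c$ edges of types $s_i$, where $c$ depends only on the subtree. With probability at least $1-\rho^{|\lambda|-c}$, one of these edges is closed. On that event the labels on the two subtrees are independent and have their original laws.

**Lemma 4.1.** *The map $T\mapsto\beta_T$ is Borel, takes values in the free mixing actions, and sends simultaneously conjugate sequences to conjugate actions.*

*Proof.* The Borel $\Gamma$-space underlying $Y_a$ is fixed, and the finite-dimensional marginals of its measure are Borel in $a$. A conjugacy from $a$ to $b$, applied to every $z$-label, is a conjugacy $Y_a\to Y_b$. Freeness is inherited from $X$.

For mixing, let $\varphi,\psi$ be bounded functions of $x\in X$ and of the labels on $Ex$, where $E\subset\Gamma$ is finite. By Proposition 3.1(c), the probability that some $F$-class meets both $Ex$ and $E\gamma x$ tends to $0$ as $\gamma\to\infty$. Outside this event, $\varphi$ and $\psi\circ\gamma$ are independent given $x$. So mixing follows from mixing of $X$. ∎

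## 5. Markings

Let $Y$ be a free pmp $\Gamma$-space, and let $\Gamma\times F$ act coordinatewise on $Y\times V$. A Borel set $\Sigma\subset Y\times V$ with countable sections $\Sigma_y$ carries the measure obtained by integrating counting measure over $Y$.

**Definition.** A *marking* of $Y$ is a $\Gamma\times F$-invariant Borel set $\Sigma\subset Y\times V$, with nonempty countable sections, on which $\Gamma$ has a fundamental domain of finite measure. The quotient $D(\Sigma)=\Gamma\backslash\Sigma$, with normalized measure, is a pmp $F$-space. The marking is *ergodic* if this $F$-space is ergodic.

A marking assigns a subset of $V$ to each orbit. It lifts to every extension of $Y$. A stable OE of ergodic actions transports a marking $\Sigma$ to a marking $\Sigma'$ with $D(\Sigma')\cong D(\Sigma)$ as $F$-spaces. Indeed, one can move the fundamental domain so that it lies over the domain of the stable OE, and then apply that map to the first coordinate.

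The spaces $Y_0$ and $Y_a$ have the *canonical marking* $\Sigma_y=p(\Gamma y)$. Its fundamental domain $\{(y,p(y))\}$ identifies $D(\Sigma)$ with the $F$-space $Y_0$ or $Y_a$, respectively.

### Local rigidity

Choose a fundamental domain of a marking and enumerate its sections. This produces a *presentation*, consisting of:

- a set $D\subset Y\times\mathbb N$ of finite measure;
- the torus coordinate $q:D\to\mathbb T^2$;
- for each $f\in F$, a map $c_f:D\to\Gamma\times\mathbb N$, where $c_f(y,n)=(\gamma,n')$ means $f\cdot(y,n)=(\gamma y,n')$.

We have $q(f\cdot d)=fq(d)$. Say that presentations converge if the sets $D$ converge in measure of symmetric difference, and $q$ and each $c_f$ converge in measure. (Extend these maps by an isolated dummy value outside $D$.) This topology is separable and metrizable.

The next lemma is a form of the rigidity argument in [Bu, Io2].

**Lemma 5.1.** *If presentations of markings $\Sigma_k$ converge to a presentation of $\Sigma$, then $\Sigma_k\cap\Sigma$ is non-null for all large $k$. Consequently, $Y$ has only countably many ergodic markings.*

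*Proof.* Let $\eta_k$ be the law of $q-q_k$ for the normalized measure on $D\cap D_k$. Then $\eta_k\to\delta_0$ weakly. Fix $f\in F$. Outside a set whose measure tends to $0$, the two actions of $f$ agree, and there $(q-q_k)(f\cdot d)=f\big((q-q_k)(d)\big)$. So $\|f_*\eta_k-\eta_k\|\to0$ in total variation.

Suppose $\Sigma_k\cap\Sigma$ is null along a subsequence. Then $\eta_k(\{0\})=0$ along it. Identify $\mathbb T^2$ with $[-\frac12,\frac12)^2$ and push $\eta_k$ to the projective line. Each $f$ acts linearly near $0$, so any weak limit is an $F$-invariant probability measure on $\mathbb P^1(\mathbb R)$. By Furstenberg's lemma, $F$ is then relatively compact in $\mathrm{SL}_2(\mathbb R)$ or preserves a set of one or two lines. Both are impossible for a discrete nonabelian free group.

Distinct ergodic markings have null intersection. An uncountable subset of a separable metric space has a non-isolated point. The second assertion follows. ∎

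### Selections

Let $\Sigma$ be a marking of $Y_0$ or $Y_a$, and let $L\le F$. A *selection of $L$-classes* is a measurable map $J$ that assigns to $(y,v)\in\Sigma$ a finite, possibly empty, set of $L$-classes in $\Gamma y$, with $J(\gamma y,v)=J(y,v)$. For $L=\{1\}$ we speak of a selection of points. For $K\le F$, the selection is *$K$-invariant* if $J(y,kv)=J(y,v)$ for all $k\in K$. A finite union of $K$-invariant selections is again one.

**Lemma 5.2.** *An $H$-invariant selection of points is empty. An $H$-invariant selection of $F$-classes, or of $\Lambda$-classes, has at most one member.*

*Proof.* Identify $D(\Sigma)$ with a fundamental domain $D$. For $d=(u,v)\in D$, write $h^n\cdot d=(u_n,h^nv)$. The sections of $D$ are finite and $v\in V$, so the sequence $(u_n)$ takes each value only finitely often.

If $J$ selects points and $\gamma u\in J(d)$ on a non-null set, recurrence gives $\gamma u_n\in J(d)$ for infinitely many $n$. This is impossible.

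Now suppose $J$ selects at least two classes on a non-null set. There are $\gamma,\gamma'\in\Gamma$ and a non-null $E\subset D$ on which $\gamma u$ and $\gamma'u$ lie in distinct members of $J(d)$. After shrinking $E$, one of the following holds throughout $E$:

1. $\gamma'u\notin F\gamma u$;
2. $J$ selects $\Lambda$-classes, and $\gamma'u=f\gamma u$ for a fixed $f\in F\setminus\Lambda$.

For almost every $d\in E$, recurrence and the pigeonhole principle give distinct $O,O'\in J(d)$ and infinitely many $n$ with $h^n\cdot d\in E$, $\gamma u_n\in O$ and $\gamma'u_n\in O'$.

In case 1, $\gamma'\gamma^{-1}O\cap O'$ is infinite, contrary to Proposition 3.1(b). In case 2, $f$ sends two distinct points of $O$ into $O'$, so $f\Lambda f^{-1}\cap\Lambda\ne\{1\}$. But the free factor $\Lambda$ is malnormal in $F$. ∎

**Lemma 5.3.** *The transformation $h$ is ergodic on $Y_0$.*

*Proof.* Apply Lemma 2.1 to $Y_0\to X$, with the $F$-classes as indices. The sets $J_n$, and also $y\mapsto\{Fy\}$, are $H$-invariant selections for the canonical marking. By Lemma 5.2, $J_n\subset\{Fy\}$. So an invariant function depends only on $x$ and the labels on $Fx$. It is therefore a function on the product $F$-space $X\times\mathbb T^2\times\{\pm1\}^F$. Here $h$ is ergodic on the first factor and mixing on the other two. ∎

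### The functions invariant under $h$

**Lemma 5.4.** *Let $\Sigma_0$ be a marking of $Y_0$ such that $h$ is ergodic on $D_0=D(\Sigma_0)$. Let $\Sigma$ be its lift to $Y_a$, and put $D=D(\Sigma)$.*

*(i) Suppose $\Sigma_0$ has an $H$-invariant selection $J$ of a single $H$-class. Let $\zeta:D\to Z$ be the $z$-label of that class. Then $\zeta$ has law $\nu$, and the $h$-invariant functions on $D$ are exactly the functions of $\zeta$.*

*(ii) If $h$ is not ergodic on $D$, then such a selection exists.*

*Proof.* The fibres of $D\to D_0$ are the spaces of $z$-labellings.

(i) The variable $\zeta$ is $h$-invariant, has law $\nu$, and is independent of $D_0$. So $D$ factors onto $D_0\times Z$, with $h$ acting trivially on $Z$. By the Markov property, each fibre of this factor map is a product, indexed by the components of the forest with $J$ removed. These components are the branches attached to $J$ and the $\Lambda$-classes not containing $J$.

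Apply Lemma 2.1, and fix a typical value of the coordinate in $Z$. The attachment points of the selected branches form an $H$-invariant selection of points. The selected $\Lambda$-classes, together with the class containing $J$, form an $H$-invariant selection of $\Lambda$-classes. By Lemma 5.2, no component is selected. So every invariant function factors through $D_0\times Z$, and hence through $Z$.

(ii) Take a nonzero $h$-invariant $\varphi\in L^2_0(D)$. It has mean zero on almost every fibre, since $h$ is ergodic on $D_0$. By Lemmas 2.1 and 5.2 and ergodicity, there is an $H$-invariant selection of one $\Lambda$-class $O(d)$, for $d\in D_0$, such that $\varphi$ depends over $d$ only on the labels in $O(d)$.

For $u\in O(d)$, write this function as $\varphi_{d,u}\big((z(\lambda u))_\lambda\big)$, with $\varphi_{d,u}\in L^2_0(\nu_a)$. Then
$$\varphi_{d,\lambda u}=U_\lambda\varphi_{d,u},\qquad \varphi_{h\cdot d,u}=\varphi_{d,u}.$$
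By separability, there is a nonzero $\xi\in L^2_0(\nu_a)$ such that
$$B(d)=\{u\in O(d):\|\varphi_{d,u}-\xi\|<\|\xi\|/4\}$$
is nonempty on a non-null set. Since $B(h\cdot d)=B(d)$, it is nonempty almost everywhere. If $u,\lambda u\in B(d)$, then $\|U_\lambda\xi-\xi\|<\|\xi\|/2$. By (4.3), this bounds $|\lambda|$.

Contract the $h$-edges of $O(d)$. This gives an oriented tree whose vertices are $H$-classes, in which the distance from $Hu$ to $H\lambda u$ is $|\lambda|$. The image of $B(d)$ is bounded, so it has a unique centre, which is a vertex or the midpoint of an edge. Let $J(d)$ be that vertex, or the initial vertex of that edge. ∎

For a pmp $F$-space $D$, let $P_D$ be the projection onto the $h$-invariant vectors of $L^2_0(D)$. Define an operator $R_D$ on the range of $P_D$ by
$$R_D\varphi=P_D(\varphi\circ s_0).$$
Apply Lemmas 5.3 and 5.4(i) to the canonical marking, with $J(y)=Hy$. Together with (4.2), this gives:

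**Corollary 5.5.** *The $h$-invariant functions on $Y_a$ are the functions of $z(y)$, and $R_{Y_a}$ is $\rho$ times a unitary. In particular, since $\rho<1$, the canonical marking of $Y_a$ is ergodic.*

### Descent to the base

**Lemma 5.6.** *Let $\Sigma$ be an ergodic marking of $Y_a$ for which every $F$-invariant selection of $\Lambda$-classes is empty. Then $\Sigma$ is the lift of an ergodic marking of $Y_0$.*

*Proof.* Extend $Y_0$ by two conditionally independent copies $z,z'$ of the Markov field, and by independent uniform variables $c(O)\in[0,1]$, one for each $\Lambda$-class $O$. Call the result $\tilde Y$. For $t\in[0,1]$, let $y^t\in Y_a$ be the point that uses $z'$ on the classes with $c(O)<t$ and $z$ on the others. Each $y^t$ is a factor map $\tilde Y\to Y_a$. Let $\Sigma^t$ be the lift of $\Sigma$ along it.

For every measurable function $\psi$ on $Y_a$, we have $\psi(y^t)\to\psi(y^0)$ in measure as $t\to0$. This is clear if $\psi$ depends only on $Y_0$ and finitely many $z$-labels, and follows in general by approximation. Hence the lifts of a fixed presentation of $\Sigma$ converge as $t\to0$. By Lemma 5.1, $\Sigma^0\cap\Sigma^{1/n}$ is non-null for some $n$.

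The fibres of $D(\Sigma^0)\to D(\Sigma)$ are products indexed by the $\Lambda$-classes, with coordinates $(z'|_O,c(O))$. By Lemma 2.1 and the hypothesis, $\Sigma^0$ is ergodic. Therefore $\Sigma_{y^0}\subset\Sigma_{y^{1/n}}$ almost surely.

The law of $(y^0,y^{1/n})$ is symmetric, and equals the law of each pair $(y^{j/n},y^{(j+1)/n})$. It follows that $\Sigma_{y^0}=\Sigma_{y^1}$ almost surely. Since $y^0$ and $y^1$ are independent given $y_0\in Y_0$, the set $\Sigma$ is the lift of
$$\Sigma_0=\{(y_0,v):\mathbb P(v\in\Sigma_y\mid y_0)=1\}.$$

It remains to find a fundamental domain for $\Sigma_0$. Let $D$ be one for $\Sigma$, and put $m(y_0,v)=\mathbb P((y,v)\in D\mid y_0)$. Then $\sum_\gamma m(\gamma y_0,v)=1$ on $\Sigma_0$. In each $\Gamma$-orbit of $\Sigma_0$, choose one of the finitely many points that maximize $m$. This gives a fundamental domain. Its measure is $\int_{\Sigma_0}m$, which equals the finite measure of $D$. Finally, $D(\Sigma_0)$ is a factor of $D(\Sigma)$, so it is ergodic. ∎

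## 6. Recovering the parameter

The space $Y_0$ depends on neither $a$ nor $\rho$. By Lemma 5.1, we can choose $\rho\in(0,1)$ such that
$$\rho\ne\|R_{D(\Sigma_0)}\|\quad\text{for every ergodic marking }\Sigma_0\text{ of }Y_0.\tag{6.1}$$

**Proposition 6.1.** *If $a,b$ are admissible and $Y_a,Y_b$ are stably orbit equivalent, then $a$ and $b$ are simultaneously conjugate.*

*Proof.* The stable OE matches the orbits of $Y_a$ with those of $Y_b$. It transports the canonical marking of $Y_a$ to a marking $\Sigma'$ of $Y_b$. Its inverse transports the canonical marking of $Y_b$ to a marking $\Sigma''$ of $Y_a$. Both are ergodic.

*Step 1: one of these markings descends.* Suppose that $\Sigma'$ and $\Sigma''$ have $F$-invariant selections $J'$ and $J''$ of $\Lambda$-classes, each nonempty on a non-null set. By ergodicity they are nonempty almost everywhere. Work in a pair of matched orbits. For a $p$-label $v$ occurring in the orbit of $Y_a$, put
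$$J(v)=\bigcup_{O\in J'(v)}\ \bigcup_{u\in O}J''(p(u)).$$
This set is finite, because each $p(O)$ lies in one $F$-orbit of $V$. So $J$ is a nonempty $F$-invariant selection of $\Lambda$-classes for the canonical marking of $Y_a$.

The selection $p(y)\mapsto\{\Lambda y\}$ is $H$-invariant. By Lemma 5.2, $J(p(y))=\{\Lambda y\}$. Invariance under the generator $g$ now gives $\Lambda gy=\Lambda y$, contradicting freeness.

After exchanging $a$ and $b$ if necessary, Lemma 5.6 therefore shows that $\Sigma'$ is the lift of an ergodic marking $\Sigma_0$ of $Y_0$. Put $D=D(\Sigma')$ and $D_0=D(\Sigma_0)$. As $F$-spaces, $D\cong Y_a$.

*Step 2: identifying $Z$.* The subspace $L^2(D_0)\subset L^2(D)$ is $F$-invariant, so $R_{D_0}$ is a restriction of $R_D$. By Corollary 5.5, $R_D$ is $\rho$ times a unitary. If $h$ were not ergodic on $D_0$, we would have $\|R_{D_0}\|=\rho$, contrary to (6.1). So $h$ is ergodic on $D_0$, while it is not ergodic on $D$.

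Lemma 5.4, applied with $b$, gives a selection $J$ of one $H$-class on $\Sigma_0$. Its label $\zeta:D\to Z$ generates the $h$-invariant $\sigma$-algebra. So does the map $z:Y_a\to Z$, under the identification $D\cong Y_a$. Both maps have law $\nu$. Hence $\zeta=\Phi\circ z$ for some $\Phi\in\mathrm{Aut}(Z,\nu)$.

*Step 3: identifying the generators.* Fix $i$ and put $a_i'=\Phi a_i\Phi^{-1}$. By (4.2) in $Y_a$, the law of $(\zeta(d),\zeta(s_i\cdot d))$ is
$$\rho\operatorname{gr}(a_i')+(1-\rho)\,\nu\otimes\nu .$$

We compute the same law in $Y_b$, conditioning on $d_0\in D_0$. Choose points $u\in J(d_0)$ and $u'\in J(s_i\cdot d_0)$ measurably in $d_0$. For $\lambda\in\Lambda$, let $m(\lambda)$ be the probability that $u'=\lambda u$. When $u'\notin\Lambda u$, the two labels are independent. Apply (4.2) and compare the parts that are singular with respect to $\nu\otimes\nu$. This gives
$$\rho\operatorname{gr}(a_i')=\sum_{\lambda\in\Lambda}m(\lambda)\rho^{|\lambda|}\operatorname{gr}(b_\lambda).$$

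Thus $b_\lambda=a_i'$ whenever $m(\lambda)>0$. Since $\sum m(\lambda)\le1$ and $\rho^2<\rho$, comparing total masses gives such a $\lambda$ with $|\lambda|\le1$. So $a_i'$ is the identity or one of the involutions $b_j$. By (4.1), $a_i'=b_i$. ∎

## 7. W\*-equivalence

**Proposition 7.1.** *If $Y_a$ and $Y_b$ are stably W\*-equivalent, then they are stably orbit equivalent.*

We use Popa's deformation/rigidity method; the step involving normalizers follows Peterson [Pe]. We need three facts about intertwining of unital subalgebras in a separable II$_1$ factor $N$.

- If a group $\mathcal G$ of unitaries generates $B$ and $B\not\prec A$, there are $w_n\in\mathcal G$ with $\|E_A(xw_ny)\|_2\to0$ for all $x,y\in N$ [Po2, Section 2; Va, Section 3].
- If $B\prec A$, then $A'\cap N\prec B'\cap N$ [Va, Lemma 3.5].
- Cartan subalgebras $A,Q$ with $A\prec Q$ are unitarily conjugate [Po1, Theorem A.1].

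*Proof.* Put $A=L^\infty(Y_b)$ and $M=A\rtimes\Gamma$, with trace $\tau$. After exchanging $a$ and $b$ if necessary, identify $L^\infty(Y_a)\rtimes\Gamma$ with $N=eMe$, where $e$ is a nonzero projection in $L^\infty(X)$. Let $Q=L^\infty(Y_a)\subset N$.

The characters of $\mathbb T^2$, composed with $p$, form a group $\mathcal G_0\cong\mathbb Z^2$ of unitaries in $Q$. Let $B=\mathcal G_0''$. Since $p$ is injective on orbits, $B'\cap N=Q$. If $B\prec Ae$ in $N$, the facts above show that $Q$ and $Ae$ are unitarily conjugate, which gives a stable OE [FM].

Suppose instead that $B\not\prec Ae$. Take $w_n\in\mathcal G_0$ with $\|E_A(xw_ny)\|_2\to0$ for $x,y\in N$. The same then holds for $x,y\in M$, because $1$ is a finite sum of projections of $A$ that the normalizer of $A$ moves under $e$.

*The deformation.* Let $\tilde M=L^\infty(Y_b\times[0,1]^\Gamma)\rtimes\Gamma$. For $0<t<1/2$, let $\alpha_t\in\mathrm{Aut}(\tilde M)$ be induced by reversing the sign $\omega(u)$ wherever the new label of $u$ is less than $t$. It fixes $e$.

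For finite $S\subset\Gamma$, put $\omega_S(y)=\prod_{\gamma\in S}\omega(\gamma y)$. Decompose $x\in M$ orthogonally as $\sum_kx_k$, where $x_k$ involves only the products $\omega_S$ with $|S|=k$. Then $E_M\alpha_t(x_k)=(1-2t)^kx_k$. Writing $\delta_t(x)=\alpha_t(x)-E_M\alpha_t(x)$, we obtain
$$\|\alpha_t(x)-x\|_2^2=2\sum_k\big(1-(1-2t)^k\big)\|x_k\|_2^2\le2\|\delta_t(x)\|_2^2.\tag{7.1}$$

Call a group $\mathcal G$ of unitaries of $N$ *uniform* if
$$\varepsilon_t(\mathcal G):=\sup_{w\in\mathcal G}\|\alpha_t(w)-w\|_2\to0\quad\text{as }t\to0.$$

*The group $\mathcal G_0$ is uniform.* Together with the unitaries implementing the action of $F$ on $Y_a$, it gives a unitary representation $v$ of $\mathbb Z^2\rtimes F$ in $N$. As $t\to0$, the vector $e$ is asymptotically invariant for the representations $\xi\mapsto\alpha_t(v_r)\xi v_r^*$ on $L^2(e\tilde Me)$. The pair $(\mathbb Z^2\rtimes F,\mathbb Z^2)$ has relative property (T), since $F\le\mathrm{SL}_2(\mathbb Z)$ is nonamenable [Bu]. So the distance from $e$ to the $\mathbb Z^2$-invariant vectors tends to $0$, as required.

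*A mixing estimate.* For $\xi,\eta\in L^2(\tilde M)\ominus L^2(M)$ and any contractions $w_n'\in M$,
$$\langle w_n\xi w_n',\eta\rangle\to0.\tag{7.2}$$
By density, it suffices to take $\xi=x\varphi$ and $\eta=y\psi$, where $x,y\in M$ and $\varphi,\psi\in L^\infty([0,1]^\Gamma)$ have mean zero and depend on finitely many coordinates. Write $y^*w_nx=\sum_\gamma c_{n,\gamma}u_\gamma$ with $c_{n,\gamma}\in A$. The inner product is bounded by
$$\|E_M(\psi^*y^*w_nx\varphi)\|_2\le\sum_\gamma|\tau(\psi^*\gamma(\varphi))|\,\|c_{n,\gamma}\|_2 .$$
Only a fixed finite set of $\gamma$ contributes, and each term tends to $0$.

*If $\mathcal G\supset\mathcal G_0$ is uniform, so is its normalizer.* Let the unitary $u\in N$ normalize $\mathcal G$, and put $w_n'=u^*w_n^*u\in\mathcal G$. Since $w_nuw_n'=u$, we have $\|w_n\alpha_t(u)w_n'-\alpha_t(u)\|_2\le2\varepsilon_t(\mathcal G)$. Applying $1-E_M$ gives
$$\|w_n\delta_t(u)w_n'-\delta_t(u)\|_2\le2\varepsilon_t(\mathcal G).$$
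By (7.2), the left side tends to $\sqrt2\|\delta_t(u)\|_2$. By (7.1), $\|\alpha_t(u)-u\|_2\le2\varepsilon_t(\mathcal G)$.

*The contradiction.* The unitary group of $Q$ commutes with $\mathcal G_0$, so it is uniform. Hence so is the normalizer $\mathcal N$ of $Q$, which generates $N$.

Let $r_t$ be the element of least $2$-norm in the closed convex hull of $\{u\alpha_t(u)^*:u\in\mathcal N\}$. Then $\|r_t-e\|_2\le\varepsilon_t(\mathcal N)$. By uniqueness, $xr_t=r_t\alpha_t(x)$ for $x\in\mathcal N$, and hence for all $x\in N$. Therefore
$$\|\alpha_t(x)-x\|_2\le2\varepsilon_t(\mathcal N)\|x\|\qquad(x\in N).$$
But for each fixed $t$, (7.1) gives $\|\alpha_t(e\omega_S)-e\omega_S\|_2^2\to2\tau(e)$ as $|S|\to\infty$. This contradicts $\varepsilon_t(\mathcal N)\to0$. ∎

**Proof of Theorem A.** Lemma 4.1 gives the map and (1)⇒(2). The implication (2)⇒(3) is immediate. Propositions 7.1 and 6.1 give (3)⇒(1). ∎

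**Proof of Corollary B.** Parts 1 and 3 follow at once from Theorem A. Isomorphism of countable torsion-free abelian groups is Borel complete [PS], and graph isomorphism is complete analytic. So for part 2 it suffices to reduce the former to $\mathsf C$.

Given an infinite torsion-free abelian group $G$, consider the transformations
$$(x,y)\mapsto(y,x),\qquad(x,y)\mapsto(x,x+y)$$
of $\hat G\times\hat G$ with Haar measure. Viewing $\hat G$ inside $\mathbb T^{\mathbb N}$ shows that this assignment is Borel. Isomorphic groups give conjugate pairs.

By Fourier expansion and torsion-freeness, the functions invariant under the second map are the functions of $x$. So a conjugacy between the pairs for $G$ and $G'$ has the form $\phi\times\phi$, where $\phi$ is a measure isomorphism and $\phi(x+y)=\phi(x)+\phi(y)$ almost everywhere. Composition with $\phi$ and with $\phi^{-1}$ takes characters to characters. Hence $G\cong G'$. ∎

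## 8. Proof of Theorem C

The notation in this section is independent of the preceding construction. Let $\Gamma=\Gamma_1\times\Gamma_2$, where $\Gamma_1,\Gamma_2$ are non-isomorphic, torsion-free, non-elementary subgroups of hyperbolic groups. We use the following facts.

**(R1)** The crossed product of any free ergodic action of $\Gamma$ has a unique Cartan subalgebra up to unitary conjugacy (Popa–Vaes [PV, Theorem 1.1]). So W\*-equivalence coincides with OE.

**(R2)** Two orbit equivalent free actions of $\Gamma$ in which both factors act ergodically are conjugate modulo an automorphism of $\Gamma$ (Monod–Shalom [MS, Theorem 1.6]).

**(R3)** Every automorphism of $\Gamma$ preserves both factors. Indeed, $\Gamma_1\cup\Gamma_2$ is the set of elements with nonabelian centralizer, and $\Gamma_1\not\cong\Gamma_2$.

### Part 1

Let $\Gamma_1,\Gamma_2$ be the fundamental groups of closed hyperbolic manifolds of dimensions $3$ and $4$ with trivial isometry groups. Such manifolds exist by [BL]. By Mostow rigidity and (R3), every automorphism of $\Gamma$ is inner. By (R1) and (R2), conjugacy, OE and W\*-equivalence coincide on free mixing actions. Apply Corollary B(3).

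### Part 2

The crossed product construction is Borel, and isomorphism of separable von Neumann algebras reduces to $\mathsf U$ [ST1, ST2]. By (R1), it remains only to reduce $\mathsf U$ to OE of free ergodic actions of $\Gamma=\mathbb F_2\times\mathbb F_\infty$.

Let $\mathcal H$ be a real Hilbert space with orthonormal basis $(e_k)_{k\ge1}$, and let $G$ be its orthogonal group with the strong topology. Left translation on sequences $C=(C_k)_{k\ge1}$ of closed subsets of $G$ is a universal Borel $G$-space [BK, Theorem 2.6.1]. Since $U(\ell^2)$ is a closed subgroup of $G$, the relation $\mathsf U$ reduces to this orbit relation [BK, Theorem 2.3.5]. We encode $C$ first in a metric space, then in a representation, and finally in an action.

**Step 1: a metric space.** This coding is in the spirit of [GK]. Let $G$ act on the first factor of $\mathcal H\otimes\mathcal H$. The map
$$j(g)=\sum_k2^{-k}ge_k\otimes e_k$$
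is an equivariant homeomorphic embedding of $G$ into the unit ball, and its image omits $0$. Let $S$ be the unit sphere of $\mathcal H$. Put $K_0=\{0\}$ and, for $k\ge1$,
$$K_{3k-2}=S\otimes\tfrac12(e_1+e_k),\qquad K_{3k-1}=S\otimes e_k,\qquad K_{3k}=\{0\}\cup\overline{j(C_k)}.$$
Define the closed set
$$K(C)=\bigcup_{i\ge0}K_i\times\{10^{i+1}\}\subset\mathcal E:=(\mathcal H\otimes\mathcal H)\oplus\mathbb R .$$
Then $K(gC)=gK(C)$.

Conversely, suppose there is an isometry of $K(C)$ onto $K(C')$. It permutes the levels, since they are the classes of the relation "distance at most $2$". It preserves differences of heights up to an error of at most $2$. These differences determine the unordered pair of levels, so the isometry preserves the index of each level.

It therefore preserves distances between first coordinates. So it induces an isometry of $\bigcup K_i$ onto $\bigcup K_i'$ that fixes $0$, and this extends to an orthogonal operator $W$ on $\mathcal H\otimes\mathcal H$ with $WK_i=K_i'$. The operator $W$ preserves every $\mathcal H\otimes e_k$ and every $\mathcal H\otimes(e_1+e_k)$. Hence $W=g\otimes1$ for some $g\in G$. Intersecting $gK_{3k}=K_{3k}'$ with $j(G)$ gives $gC_k=C_k'$.

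**Step 2: a representation.** Using Borel selectors, choose in a Borel way a dense sequence $(x_n)$ in $K(C)$ in which every term is repeated infinitely often. Let $\mathcal K$ be the real Hilbert space spanned by unit vectors $\epsilon(x)$, for $x\in\mathcal E$, with
$$\langle\epsilon(x),\epsilon(y)\rangle=e^{-\|x-y\|^2}.$$
The group $G$ acts orthogonally on $\mathcal K$.

Let $S_{\rm fin}$ be the group of finitely supported permutations of $\mathbb N$. Let $\pi_C$ be its representation by permuting the factors of the infinite tensor product
$$\bigotimes_n(\mathcal K,\epsilon(x_n)).$$
For any permutation $\theta$ of $\mathbb N$, put $\pi^\theta(s)=\pi(\theta s\theta^{-1})$.

**Lemma 8.1.**

*(i) If $C'\in GC$, then $\pi_C\cong\pi_{C'}^\theta$ for some $\theta$.*

*(ii) If nonzero multiples of the complexifications of $\pi_C$ and $\pi_{C'}^\theta$ are equivalent for some $\theta$, then $C'\in GC$.*

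*(iii) $\pi_C$ is faithful and has no nonzero finite-dimensional subrepresentation.*

*Proof.* Let $(x_n')$ be the sequence chosen for $C'$.

(i) Let $C'=gC$. The sequences $(gx_n)$ and $(x_n')$ both visit every nonempty open subset of $K(C')$ infinitely often. Match their indices by back-and-forth, with error less than $2^{-k}$ at the $k$th step. This gives a permutation $\theta$ with
$$\sum_n\big(1-\langle\epsilon(gx_n),\epsilon(x'_{\theta n})\rangle\big)\le\sum_n\|gx_n-x'_{\theta n}\|^2<\infty.$$
By von Neumann's criterion [vN], the reference sequences $(\epsilon(gx_n))$ and $(\epsilon(x'_{\theta n}))$ define the same infinite tensor product. Applying $g$ to every factor and reindexing by $\theta$ gives the required orthogonal equivalence.

(ii) For every unit vector $\xi$ in a multiple of the complexification of $\pi_C$,
$$\langle\pi_C((n\ m))\xi,\xi\rangle-e^{-2\|x_n-x_m\|^2}\to0\qquad(n,m\to\infty,\ n\ne m).\tag{8.1}$$
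Indeed, the difference is eventually zero if $\xi$ agrees with the reference vectors outside finitely many tensor factors, and such vectors are dense.

The assumed equivalence therefore gives
$$e^{-2\|x_n-x_m\|^2}-e^{-2\|x'_{\theta n}-x'_{\theta m}\|^2}\to0\qquad(n,m\to\infty).$$
So, for $n_k\to\infty$, the sequence $(x_{n_k})$ is Cauchy if and only if $(x'_{\theta n_k})$ is Cauchy. The rule $\lim x_{n_k}\mapsto\lim x'_{\theta n_k}$ is well defined and preserves distances. Every point of $K(C)$ and of $K(C')$ is such a limit, so these spaces are isometric. Step 1 gives $C'\in GC$.

(iii) Every nontrivial normal subgroup of $S_{\rm fin}$ contains the alternating group. The alternating group acts trivially in every finite-dimensional unitary representation. So if either assertion failed, there would be a unit vector on which all transpositions act by the same sign. This contradicts (8.1), since two distinct points each occur infinitely often in $(x_n)$. ∎

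**Step 3: an action.** Take the transpositions as a free basis of $\mathbb F_\infty$, and let $q:\mathbb F_\infty\to S_{\rm fin}$ be the quotient map. Conjugation by any permutation $\theta$ permutes this basis, so it lifts to an automorphism of $\mathbb F_\infty$.

Let $\sigma$ be the real cyclic representation of $\mathbb F_2$ associated with Haagerup's positive definite function $(2/3)^{\operatorname{length}}$. Write $\mathrm{reg}$ for the regular representation of $\mathbb F_2$. Then:

- the coefficients of $\sigma$ vanish at infinity;
- $\sigma$ is not contained in a multiple of $\mathrm{reg}$, because $2/3>1/\sqrt3$ [Ha, Section 3];
- $\sigma\otimes\sigma$ is contained in a multiple of $\mathrm{reg}$, because $3(2/3)^4<1$ and so a total set of its vectors has square-summable coefficients.

Let $\sigma_s\ne0$ be the largest subrepresentation of the complexification of $\sigma$ that is disjoint from $\mathrm{reg}$.

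Let $\alpha_C$ be the Gaussian action of $\Gamma=\mathbb F_2\times\mathbb F_\infty$ associated with
$$\big(\sigma\otimes(\pi_C\circ q)\big)\oplus\ell^2_{\mathbb R}(\Gamma).$$
This action is free, since it has a Bernoulli factor. Both $\mathbb F_2$ and $\mathbb F_\infty$ act ergodically, since neither restriction of the representation has a nonzero finite-dimensional subrepresentation.

The map $C\mapsto\alpha_C$ is Borel. To see this, use the elementary tensors obtained by replacing finitely many reference vectors by members of a fixed countable dense subset of $\mathcal K$, together with their translates. Their inner products are Borel in $C$. This realizes $\alpha_C$ as a Borel family of Gaussian measures on $\mathbb R^I$, for a fixed countable $\Gamma$-set $I$.

If $C'\in GC$, Lemma 8.1(i) shows that $\alpha_C$ and $\alpha_{C'}$ are conjugate modulo an automorphism of $\Gamma$. So they are orbit equivalent.

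Conversely, suppose they are orbit equivalent. By (R2) and (R3), they are conjugate modulo an automorphism $\psi_1\times\psi_2$. The Koopman representation of $\alpha_C$ on $L^2_0$ is the sum of the positive symmetric powers of the complexified defining representation. By Fell absorption and the property of $\sigma\otimes\sigma$, all powers of order at least two restrict on $\mathbb F_2$ to subrepresentations of a multiple of $\mathrm{reg}$. So does the summand $\ell^2(\Gamma)$.

Hence the largest $\mathbb F_2$-invariant subspace of $L^2_0$ disjoint from $\mathrm{reg}$ carries the $\Gamma$-representation $\sigma_s\otimes(\pi_C\circ q)$. The conjugacy preserves these subspaces, because $\mathrm{reg}\circ\psi_1\cong\mathrm{reg}$. Restricting to $\mathbb F_\infty$, we find that nonzero multiples of the complexifications of $\pi_C\circ q$ and $\pi_{C'}\circ q\circ\psi_2$ are equivalent.

By faithfulness, $\psi_2(\ker q)=\ker q$. So $\psi_2$ induces an automorphism of $S_{\rm fin}$. Every such automorphism is conjugation by a permutation of $\mathbb N$ [DM, Section 8.2]. Lemma 8.1(ii) now gives $C'\in GC$.

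Thus $C\mapsto\alpha_C$ is a Borel reduction to OE. By (R1), composing it with the crossed product construction gives a Borel reduction to isomorphism of II$_1$ factors. ∎
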